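\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lcorollary}[ltheorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\cW{\mathcal{W}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cB{\mathcal{B}}
\def\fh{\mathfrak{h}}
\def\PH{\operatorname{PH}}
\def\Jac{\operatorname{Jac}}
\def\supp{\operatorname{supp}}
\def\Htr{\operatorname{H}^{tr}}

\title[Generic pathology of center foliations]{Invariance principle and generic pathology\\ of one-dimensional center foliations}
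\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $2\leq r\leq\infty$, the center foliation fails to be absolutely continuous on an open and dense set of $C^r$ volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center. Nothing is assumed about the manifold, the dimensions of the strong bundles or the growth of the center leaves. For one-dimensional centers, this confirms a conjecture of Hirayama and Pesin.

The proof uses an invariance principle for non-compact center leaves, which turns absolute continuity into a linear equation on the center bundle.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about Fubini's theorem along the \emph{center foliation} of a volume-preserving partially hyperbolic diffeomorphism. The two strong foliations are always absolutely continuous, and the ergodic theory of these systems rests on that fact. The center foliation can be very different. In examples due to Katok (see~\cite{Mi}) and to Shub and Wilkinson~\cite{SW}, a set of full volume meets each center leaf in a set of zero length. \emph{Is this the typical behavior?}

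Hirayama and Pesin~\cite{HP} conjectured that absolute continuity typically fails. Rodriguez Hertz, Rodriguez Hertz and Ures~\cite{HHUsurvey} pose the problem of finding a $C^1$ open and $C^\infty$ dense set of diffeomorphisms where it does.

Most known cases rely on an argument of Ma\~n\'e: along an absolutely continuous foliation, a positive Lyapunov exponent forces arcs to grow at least at that rate. This is useful when the growth is known beforehand, as for compact leaves~\cite{SW,RW,HP} or in the homotopy class of a toral automorphism~\cite{SX,VY}. Avila, Viana and Wilkinson~\cite{AVW1,AVW2} showed that absolute continuity is rigid for perturbations of time-one maps of geodesic flows of negatively curved surfaces, and for circle fibrations in dimension three.

For center leaves that are expanded, the closest earlier result is due to Gogolev~\cite{Go}. He solved the problem for Anosov diffeomorphisms of $\mathbb T^3$, by characterizing absolute continuity through periodic data. His proof needs a linear model and a one-dimensional strong unstable bundle, and he asks what happens in higher dimension.

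Here we treat all systems with one-dimensional center. Let $M$ be a closed connected manifold with a smooth normalized volume $m$. We denote by $\PH^r_m(M)$ the space of $C^r$ partially hyperbolic diffeomorphisms which preserve $m$ and whose center bundle has dimension one. The definitions are recalled below.

\begin{ltheorem}\label{t.generic}
For every $r\in\{2,3,\dots,\infty\}$ there is a $C^r$ open and dense set $\cU\subset\PH^r_m(M)$ such that no $f\in\cU$ has an absolutely continuous center foliation.
\end{ltheorem}

The elements of $\cU$ are ergodic. When the center exponent is not zero, they display the phenomenon found by Katok, Shub and Wilkinson.

\begin{ltheorem}\label{t.singular}
If $f\in\cU$ has a non-zero center Lyapunov exponent, then for any center foliation of $f$ there is a set of full volume which meets every leaf in a set of zero length.
\end{ltheorem}

These results apply for instance near time-one maps of volume-preserving Anosov flows and near toral automorphisms with one-dimensional center, in any dimension. We stress that Theorem~\ref{t.generic} falls short of the problem in~\cite{HHUsurvey} on two points: the center is one-dimensional, and openness holds in the $C^r$ topology rather than in the $C^1$ topology.
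\medskip

From now on $f$ belongs to $\PH^2_m(M)$. Thus there is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, with $\dim E^c=1$, and a Riemannian metric such that for all unit vectors $v^*\in E^*(x)$,
$$\|Df v^s\|<\min(1,\|Df v^c\|),\qquad \max(1,\|Df v^c\|)<\|Df v^u\|.$$
We write $E^{cs}=E^s\oplus E^c$, $E^{cu}=E^c\oplus E^u$, $d=\dim E^u$, and
$$\lambda^c(f)=\int\log\|Df|_{E^c}\|\,dm.$$
This number depends continuously on $f$. It is the center Lyapunov exponent when $m$ is ergodic.

\subsection{Center foliations and their disintegrations}
The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\cW^s$ and $\cW^u$. By a \emph{center foliation} $\cW^c$ we mean the intersection of two invariant foliations $\cW^{cs}$, $\cW^{cu}$ tangent to $E^{cs}$, $E^{cu}$. The set $\cU$ is defined in terms of the bundles only, so we do not need these foliations to be unique or to persist under perturbation.

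Disintegrating $m$ in foliation boxes gives, for almost every $x$, a Radon measure $m^c_x$ on the leaf $\cW^c(x)$. It is defined up to a positive factor, and $f_*m^c_x$ is proportional to $m^c_{f(x)}$; see~\cite[Section 3]{AVW1}.

\begin{definition}
The center foliation is \emph{absolutely continuous} if $m^c_x$ is equivalent to the arc length for almost every $x$.
\end{definition}

This property is also called Lebesgue disintegration. It follows from the absolute continuity of the holonomies~\cite{AVW1}, so Theorem~\ref{t.generic} excludes that stronger property as well.

\subsection{Unstable measures under center holonomies}
The conditional measures of $m$ along $\cW^u$ are known explicitly~\cite{PS}. Writing $J^u=|\det Df|_{E^u}|$, they are proportional to the measures $\mu^u_x$ with density
\begin{equation}\label{e.gibbs}
z\mapsto\prod_{n\geq1}\frac{J^u(f^{-n}(x))}{J^u(f^{-n}(z))}
\end{equation}
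with respect to the volume of $\cW^u(x)$. These measures are defined at every point and depend continuously on it. Moreover $f_*\mu^u_x=J^u(x)^{-1}\mu^u_{f(x)}$.

If $y$ is close to $x$ in $\cW^c(x)$, sliding along the center leaves inside $\cW^{cu}(x)$ defines a \emph{center holonomy} $\fh_{x,y}$ from a neighborhood of $x$ in $\cW^u(x)$ to a neighborhood of $y$ in $\cW^u(y)$.

\begin{maintheorem}
Let $f\in\PH^2_m(M)$ be ergodic, with $\lambda^c(f)\geq0$ and with an absolutely continuous center foliation. Then for \emph{every} $x\in M$ and every $y$ close to $x$ in $\cW^c(x)$, the holonomy $\fh_{x,y}$ sends $\mu^u_x$ to a multiple of $\mu^u_y$.
\end{maintheorem}

In other words, the volume is locally a product inside the center-unstable leaves. Statements of this type are called invariance principles. They go back to Ledrappier~\cite{Le} and Avila--Viana~\cite{AV}, and Tahzibi and Yang~\cite{TY} formulated one in terms of entropy.

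Our model is the theorem of Crovisier and Poletti~\cite{CP}, which allows non-compact center leaves. They measure the failure of the product structure on a center-unstable rectangle by a \emph{transverse entropy}. They then show that iterates of a long rectangle cover it again and again, so that the same defect reappears at all small unstable scales. To get this covering they assume that $f$ acts quasi-isometrically along the center, which fails in general, for instance for Anosov diffeomorphisms. We will see that absolute continuity provides the covering by itself. Some hypothesis is needed, as an example of Tahzibi and Zhang shows~\cite{TZ}.

\subsection{An obstruction at periodic points}
Let $p$ be a periodic point whose center eigenvalue has modulus larger than one; we say that $p$ is \emph{center-expanding}. Its unstable manifold $W^+(p)$ has dimension $d+1$. The past of the dynamics determines a volume $m^+$ on $W^+(p)$, together with a normalization $V$ of the center direction (see Section~\ref{s.periodic}). We say that $p$ is \emph{divergence free} if
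\begin{equation}\label{e.theta}
\Theta_f(\psi):=\int d\psi(V)\,dm^+=0
\end{equation}
for every $C^1$ function $\psi$ with compact support in $W^+(p)$.

\begin{lcorollary}\label{c.divergence}
Under the assumptions of the Main Theorem, every center-expanding periodic point is divergence free.
\end{lcorollary}

The field $V$ is only H\"older continuous, but equation~\eqref{e.theta} is linear in $V$ and involves smooth test functions. This is what allows perturbations in the $C^\infty$ topology.

\begin{ltheorem}\label{t.perturb}
Let $f\in\PH^2_m(M)$ and let $p$ be a center-expanding periodic point.
\begin{enumerate}[(i)]
\item If $p$ is not divergence free, the same holds for its continuation for any diffeomorphism $C^2$ close to $f$.
\item If $p$ is divergence free, there is a $C^\infty$ volume-preserving flow $(k_\varepsilon)$, supported away from the orbit of $p$, such that $p$ is not divergence free for $f\circ k_\varepsilon$ when $\varepsilon>0$ is small.
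\end{enumerate}
\end{ltheorem}

Two natural questions remain.

\begin{question}
Can the set $\cU$ be chosen open in the $C^1$ topology?
\end{question}

\begin{question}
Does Theorem~\ref{t.generic} hold for centers of any dimension?
\end{question}

\subsection{Strategy of the proof and organization of the paper}
Suppose that the volume is not a product on center-unstable rectangles. Then the rectangles centered on some set $A$ of positive measure have transverse entropy bounded from below. In Section~\ref{s.covering} we find returns to $A$ at which the image of a center arc covers the center side of the rectangle. Pulling back, we get very thin rectangles, inside a fixed one, with the same lower bound. On the other hand, absolute continuity gives a density with respect to a product measure, and this density is almost constant on thin rectangles. This contradiction proves the Main Theorem (Section~\ref{s.entropy}). Corollary~\ref{c.divergence} and Theorem~\ref{t.perturb}(i) are obtained in Section~\ref{s.periodic}.

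Theorem~\ref{t.perturb}(ii) is proved in Section~\ref{s.perturb}. A perturbation of size $\varepsilon$ supported in a small ball changes $\Theta_f(\psi)$ directly, by a quantity of order $\varepsilon$. The difficulty is that most orbits come back to the ball. At each return they are displaced by $\varepsilon$, and the bundle $E^{cs}$ that they see may change by much more than $\varepsilon$. We show that these changes cancel after integration. Following the idea behind the linear response formulas of Ruelle~\cite{Ru} and Dolgopyat~\cite{Do}, we split the displacement in two parts. Along the stable part, $E^{cs}$ is Lipschitz. The other part is a change of variables with Jacobian $1+O(\varepsilon)$, and it can be transferred to the test function.

Theorems~\ref{t.generic} and~\ref{t.singular} are deduced in Section~\ref{s.conclusion}.

\subsection{Notations and standard facts}
\subsubsection{Metric}
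We fix a smooth metric, as in the definition of partial hyperbolicity, for which the three bundles are almost orthogonal. There is $\theta\in(0,1)$ such that for every $g$ which is $C^1$ close to $f$,
\begin{equation}\label{e.rates}
\|Dg|_{E^s_g}\|\leq\theta,\qquad \nu(x):=\|(Dg|_{E^u_g(x)})^{-1}\|\leq\theta,\qquad \nu(x)\,\|Dg|_{E^c_g(x)}\|\leq\theta .
\end{equation}
Let $P,P'$ be subspaces at nearby points $x,x'$ which are both close to $E^u$, or both close to $E^{cu}$. By domination, we can also require
\begin{equation}\label{e.angles}
\angle(Dg\,P,Dg\,P')\leq\theta\,\angle(P,P')+C\,d(x,x'),
\end{equation}
where $C$ depends on the $C^2$ norm of $g$. The same holds for $g^{-1}$ and subspaces close to $E^{cs}$.

\subsubsection{Rectangles}
We denote by $B^*_\ell(x)$ the open ball of radius $\ell$ in the leaf $\cW^*(x)$. When $f$ has a center foliation, we fix $\ell>0$ so small that $\cW^u$ and $\cW^c$ define a product structure in the center-unstable leaves at scale $100\ell$, and that for $y\in B^c_\ell(x)$,
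\begin{equation}\label{e.sides}
B^u_{\ell/2}(y)\subset\fh_{x,y}(B^u_\ell(x))\subset B^u_{2\ell}(y).
\end{equation}
The union of the sets $\fh_{x,y}(B^u_\ell(x))$ for $y\in B^c_\ell(x)$ is the \emph{rectangle} $R(x)$. Since $f$ is $C^2$ and $\dim E^c=1$, the unstable holonomies between center plaques of a center-unstable leaf are $C^1$, see~\cite{PSW,Br}.

\section{Covering property of center arcs}\label{s.covering}
In this section $f$ is ergodic and has a center foliation such that $m^c_x$ has a density with respect to the arc length, for almost every $x$. Almost every $x$ is a Lebesgue point of this density, with a positive value. We normalize $m^c_x$ so that this value is $1$. Setting $\Lambda_n(x)=\|Df^n|_{E^c(x)}\|$, we get for any arc $J\subset\cW^c(x)$,
\begin{equation}\label{e.scaling}
m^c_{f^n(x)}(f^n(J))=\Lambda_n(x)\,m^c_x(J).
\end{equation}
The derivative at a single point thus controls the mass of large arcs, with no distortion estimate.

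\subsection{Returns with covering}
The next proposition replaces the quasi-isometry assumption of~\cite{CP}.

\begin{proposition}\label{p.covering}
Assume that $\cW^c$ is absolutely continuous and that $\lambda^c(f)\geq0$. Any set $A$ of positive measure has a subset of positive measure whose points $x$ admit infinitely many $n\geq1$ with
$$f^n(x)\in A\qquad\text{and}\qquad f^n(B^c_{2\ell}(x))\supset B^c_\ell(f^n(x)).$$
\end{proposition}

\begin{proof}
We lift $f$ and $m$ to the double cover formed by the unit vectors of $E^c$, and we select an ergodic component of the lifted measure. It projects onto $m$. A point of the cover determines a positive and a negative side of the center leaf. Let $M^\pm_a$ be the $m^c_x$-mass of the arc of length $a$ issued from $x$ on each side. By absolute continuity $M^\pm_{2\ell}>M^\pm_\ell$. Hence there are $\eta,\beta^+,\beta^->0$ and a subset $\widehat A$ of the lift of $A$, with positive measure, on which
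$$M^\pm_\ell\leq\beta^\pm\qquad\text{and}\qquad M^\pm_{2\ell}\geq e^\eta\beta^\pm.$$

Almost every point of $\widehat A$ has infinitely many returns $n$ to $\widehat A$ such that $\log\Lambda_n>-\eta$. If $\lambda^c(f)>0$ this follows from the theorems of Birkhoff and Poincar\'e. If $\lambda^c(f)=0$ it is Atkinson's theorem~\cite{At}: for an ergodic system and an integrable function with zero mean, almost every point of a given set returns to that set infinitely often with a Birkhoff sum in $(-\eta,\eta)$.

At such a return, by~\eqref{e.scaling}, the image of each half of $B^c_{2\ell}(x)$ has mass larger than $\beta^\pm$. So it contains the corresponding half of $B^c_\ell(f^n(x))$.
\end{proof}

\subsection{Positive exponent}
The following is only used for Theorem~\ref{t.singular}.

\begin{proposition}\label{p.positive}
If $m^c_x$ has a density for almost every $x$ and if $\lambda^c(f)>0$, then $\cW^c$ is absolutely continuous.
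\end{proposition}

\begin{proof}
Let $O_x\subset\cW^c(x)$ be the set where the density vanishes. Up to sets of zero length, $f(O_x)=O_{f(x)}$. Choose a set $A$ of positive measure and $K>0$ such that $\|Df^{-n}|_{E^c(x)}\|\leq Ke^{-n\lambda^c(f)/2}$ for $x\in A$ and $n\geq0$. As $\log\|Df|_{E^c}\|$ is H\"older continuous, there is $\delta>0$ such that the arcs $B^c_\delta(x)$, $x\in A$, are exponentially contracted by $f^{-n}$ with bounded distortion.

For almost every $x$, the set $O_x$ has density zero at $x$. Along the returns of $x$ to $A$, the arcs $f^{-n}(B^c_\delta(f^n(x)))$ shrink to $x$. By bounded distortion, the length of $O_{f^n(x)}\cap B^c_\delta(f^n(x))$ goes to zero. Poincar\'e recurrence then shows that $O_x\cap B^c_\delta(x)$ has zero length for almost every $x\in A$.

Reduce $A$ so that the two halves of $B^c_\delta(x)$ have mass bounded from below on $A$. Almost every $y$ has arbitrarily large backward iterates $x=f^{-n}(y)$ in $A$, and $\Lambda_n(x)\to\infty$ along them. By~\eqref{e.scaling}, any given bounded arc of $\cW^c(y)$ is contained in $f^n(B^c_\delta(x))$ for one of these iterates. So $O_y$ has zero length.
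\end{proof}

\section{Transverse entropy}\label{s.entropy}
In this section we prove the Main Theorem, and $f$ satisfies its assumptions.

\subsection{Transverse entropy of a rectangle}
For $y\in B^c_\ell(x)$, we restrict $\mu^u_y$ to $\fh_{x,y}(B^u_\ell(x))$, normalize it, and pull it back by $\fh_{x,y}$. This gives a probability measure $\beta_{x,y}$ on $B^u_\ell(x)$. Our goal is to show that it does not depend on $y$.

A Borel set $P\subset M$ cuts $B^u_\ell(x)$ in two parts, and therefore cuts $R(x)$ in two strips saturated by center arcs. As in~\cite{CP}, we compare the entropy of this partition with its entropy along the unstable plaques. We weight the plaques by the normalized restriction $\overline m^c_x$ of $m^c_x$ to $B^c_\ell(x)$. Let $H(a)=-a\log a-(1-a)\log(1-a)$.

\begin{definition}
The \emph{transverse entropy} of $P$ in $R(x)$ is
$$\Htr(x,P)=H\Big(\int\beta_{x,y}(P)\,d\overline m^c_x(y)\Big)-\int H(\beta_{x,y}(P))\,d\overline m^c_x(y).$$
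\end{definition}

By strict concavity, $\Htr(x,P)\geq0$, with equality if and only if $y\mapsto\beta_{x,y}(P)$ is constant almost everywhere.

\begin{proposition}\label{p.zero}
For every Borel set $P$, we have $\Htr(x,P)=0$ for almost every $x$.
\end{proposition}

\subsection{Thin rectangles}
We cover $M$ by finitely many foliation boxes of $\cW^{cu}$, whose plaques have a product structure $Q=U\times I$, with $U$ an unstable disc and $I$ a center arc. We require that for each $x$, some box has a plaque containing the $10\ell$-neighborhood of $x$ in $\cW^{cu}(x)$. We then say that $x$ is \emph{central} in that box.

Fix a box $\cB$. For almost every plaque $Q$, let $m_Q$ be the conditional measure of $m$ and let $\alpha_Q$ be its projection to $U$. The conditional measures of $m_Q$ on center arcs are equivalent to the length, and the unstable holonomies are $C^1$. So $m_Q$ is equivalent to the product of $\alpha_Q$ with the length on $I$. Consequently, on almost every unstable plaque of $Q$, identified with $U$, we can write $\alpha_Q=\varphi\,\mu^u$ with $\varphi$ positive and integrable.

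For $z\in\cB$ and $n$ large, we set $B_n(z)=f^{-n}(B^u_{2\ell}(f^n(z)))$ and
$$e_n(z)=\frac1{\mu^u_z(B_n(z))}\int_{B_n(z)}\Big|\frac{\varphi}{\varphi(z)}-1\Big|\,d\mu^u_z.$$

\begin{lemma}\label{l.lebesgue}
For almost every $z\in\cB$, we have $e_n(z)\to0$.
\end{lemma}

\begin{proof}
Work inside one unstable leaf. If $B_n(z)$ meets $B_{n'}(z')$ and $n\leq n'$, then $B_{n'}(z')\subset f^{-n}(B^u_{6\ell}(f^n(z)))$. Since $f^n$ multiplies the measures $\mu^u$ by constants, the measure of this last set is at most $C\mu^u_z(B_n(z))$, with $C$ uniform. Vitali's argument thus gives the weak maximal inequality for the family $\{B_n(z)\}$. The diameters go to zero, so the Lebesgue differentiation theorem holds for this family.
\end{proof}

\begin{lemma}\label{l.thin}
Let $\varepsilon>0$. For almost every $x$ which is central in $\cB$, there is $n_1$ with the following property. If $n\geq n_1$ and if $x'=f^n(x)$ satisfies $f^n(B^c_{2\ell}(x))\supset B^c_\ell(x')$, then $\Htr(x',P)<\varepsilon$ for every Borel set $P$.
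\end{lemma}

\begin{proof}
Fix $\eta>0$ small and let $G_k=\{z\in\cB:\ e_n(z)\leq\eta\text{ for all }n\geq k\}$. These sets increase to a subset of full measure of $\cB$.

\begin{claim}
For almost every central $x$, there is $k$ such that $x\in G_k$ and such that every arc $J$ with $x\in J\subset B^c_{2\ell}(x)$ satisfies $m^c_x(J\setminus G_k)\leq\eta\, m^c_x(J)$.
\end{claim}
\begin{proof}
For some $k_0$, the point $x$ belongs to $G_{k_0}$ and is a density point of this set for $m^c_x$. This gives the inequality for all $k\geq k_0$ and all arcs shorter than some $\delta>0$. The longer arcs have mass bounded from below, whereas $m^c_x(B^c_{2\ell}(x)\setminus G_k)\to0$.
\end{proof}

Take $n\geq k$ large as in the statement, and let $J=f^{-n}(B^c_\ell(x'))$. This arc is contained in $B^c_{2\ell}(x)$. The unstable sides of $f^{-n}(R(x'))$ are exponentially small and meet $J$. So $f^{-n}(R(x'))$ lies in the plaque $Q$ of $x$, where it is a product $U'\times J$.

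Let $y\in J\cap G_k$. By~\eqref{e.sides}, the unstable side $S_y$ of $U'\times J$ through $y$ is contained in $B_n(y)$, and $\mu^u_y(S_y)\geq c_0\,\mu^u_y(B_n(y))$ for a uniform $c_0>0$. Hence the average of $|\varphi/\varphi(y)-1|$ on $S_y$ is at most $\eta/c_0$. It follows that the normalized measures $\mu^u_y|_{S_y}$ and $\alpha_Q|_{U'}$ differ by at most $4\eta/c_0$ on every Borel set.

We now apply $f^n$, which preserves the normalized measures $\mu^u$ and $m^c$ and commutes with the holonomies. We find that $\beta_{x',y'}(P)$ is $4\eta/c_0$-close to a number independent of $y'$, for $y'$ in a set of $\overline m^c_{x'}$-measure at least $1-\eta$. Since $H$ is uniformly continuous, $\Htr(x',P)<\varepsilon$ if $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.zero}]
Otherwise there are $\varepsilon>0$ and a set $A$ of positive measure on which $\Htr(\cdot,P)\geq\varepsilon$. We can assume that all its points are central in the same box. Proposition~\ref{p.covering} and Lemma~\ref{l.thin} then give a point $x'\in A$ with $\Htr(x',P)<\varepsilon$, a contradiction.
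\end{proof}

\subsection{Proof of the Main Theorem}
We apply Proposition~\ref{p.zero} to a countable algebra which generates the Borel sets. For almost every $x$, there is a probability measure $\beta_x$ such that $\beta_{x,y}=\beta_x$ for $\overline m^c_x$-almost every $y$. This holds in particular for a dense set of $y\in B^c_\ell(x)$. For these $y$, and for $\chi$ continuous with compact support in $B^u_\ell(x)$,
$$\int\chi\circ\fh_{x,y}^{-1}\,d\mu^u_y=c_{x,y}\int\chi\,d\beta_x .$$
By~\eqref{e.sides}, the constants $c_{x,y}$ stay in a compact subset of $(0,\infty)$. The foliations and the densities~\eqref{e.gibbs} are continuous. Letting $y\to x$, we see that $\beta_x$ is proportional to $\mu^u_x$ on $B^u_\ell(x)$.

The conclusion of the theorem therefore holds for a dense set of pairs $(x,y)$ with $y\in B^c_\ell(x)$. The same passage to the limit extends it to all of them.
\qed

\section{The center field at a periodic point}\label{s.periodic}
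In this section we define the objects that appear in~\eqref{e.theta}, and we prove Corollary~\ref{c.divergence} and Theorem~\ref{t.perturb}(i). Let $p$ be a center-expanding point of period $q$. We set $F=f^q$ and denote by $\lambda$ the center eigenvalue of $DF(p)$. Let $D\subset W^+(p)$ be a small local unstable manifold. It is a $C^2$ disc, tangent to $E^{cu}$ and foliated by plaques of $\cW^u$.

\subsection{Linearizing data}
\begin{lemma}\label{l.linear}
If $D$ is small, it carries a $C^2$ submersion $t\colon D\to\real$ and a measure $m^+$ with positive $C^1$ density such that:
\begin{enumerate}[(i)]
\item $t\circ F^{-1}=\lambda^{-1}t$, and the level sets of $t$ are the plaques of $\cW^u$;
\item $F$ has constant Jacobian with respect to $m^+$;
\item $m^+=\int\mu_a\,da$, where $\mu_a$ is a multiple of $\mu^u$ on $\{t=a\}$, whose density is continuous in the point of $D$.
\end{enumerate}
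\end{lemma}

\begin{proof}
Let $t_0$ be a smooth function near $p$, with $t_0(p)=0$, whose differential on $T_pD$ has kernel $E^u(p)$. The function $w=\lambda\, t_0\circ F^{-1}-t_0$ vanishes at $p$, as does its differential on $T_pD$. By domination, $DF^{-1}$ has spectral radius $|\lambda|^{-1}$ on $T_pD$. Pick $\kappa>|\lambda|^{-1}$ with $|\lambda|\kappa^2<1$. The first two derivatives of $F^{-n}|_D$ are $O(\kappa^n)$, so $\|w\circ F^{-n}\|_{C^2}=O(\kappa^{2n})$. Hence
$$t:=\lim_n\lambda^n\,t_0\circ F^{-n}=t_0+\sum_{n\geq0}\lambda^n\,w\circ F^{-n}$$
converges in $C^2$, and $dt(p)=dt_0(p)$. Two points of a plaque of $\cW^u$ approach each other under $F^{-n}$ at a rate $o(|\lambda|^{-n})$. So $t$ is constant on these plaques, which gives (i).

We define $m^+$ by the density $\prod_{n\geq1}\Jac(F|_D)(p)/\Jac(F|_D)(F^{-n}(z))$. The product converges in $C^1$ and gives (ii).

Since $t$ is a submersion, $m^+=\int\mu_a\,da$ with continuous densities. By (i) and (ii), $F$ sends $\mu_a$ to $c\,\mu_{\lambda a}$, with $c$ independent of $a$. Iterating backwards, we find that the ratio of the densities of $\mu_a$ at two points of a plaque is given by~\eqref{e.gibbs}.
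\end{proof}

The \emph{center field} $V$ is the section of $E^c$ over $D$ such that $dt(V)=1$. The objects $t$, $m^+$ and $V$ extend to $W^+(p)$ by iteration. As $F$ multiplies $m^+$ and $V$ by constants, $p$ is divergence free as soon as~\eqref{e.theta} holds for the functions supported in some neighborhood of $p$. Note that near a point $z\in W^+(p)$, the manifold $W^+(p)$, the function $t$ and the measure $m^+$ only depend on $f$ near the backward orbit of $z$.

\subsection{Proof of Corollary~\ref{c.divergence}}
The leaf $\cW^{cu}(p)$ is invariant under $F$, and $F^{-1}$ contracts it near $p$. So it coincides with $D$ near $p$. For $a$ small, let $\fh_a$ be the center holonomy from $\{t=0\}$ to $\{t=a\}$. The Main Theorem and Lemma~\ref{l.linear}(iii) give numbers $n(a)>0$ such that $(\fh_a)_*\mu_0=n(a)\mu_a$ near $p$, and $n(a)\to1$ as $a\to0$.

Near $p$ we have $F\circ\fh_a=\fh_{\lambda a}\circ F$ and $F_*\mu_a=c\,\mu_{\lambda a}$. Hence $n(\lambda a)=n(a)$, and so $n\equiv1$. Each curve $a\mapsto\fh_a(z)$ is an integral curve of $V$. For $\psi$ supported near $p$, we conclude that
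$$\Theta_f(\psi)=\int\!\!\int d\psi(V)(\fh_a(z))\,da\,d\mu_0(z)=\int\!\!\int\frac{d}{da}\psi(\fh_a(z))\,da\,d\mu_0(z)=0.\qed$$

\subsection{Proof of Theorem~\ref{t.perturb}(i)}
If $p$ is not divergence free, there is a smooth function $\psi$ on $M$, whose support avoids $\partial D$, such that $\int_Dd\psi(V)\,dm^+\neq0$. The disc $D$ varies continuously with $f\in\PH^2_m(M)$, and so does the bundle $E^c$. The series and the product in Lemma~\ref{l.linear} converge uniformly in a neighborhood of $f$. So this integral depends continuously on $f$.
\qed

\section{Creating divergence}\label{s.perturb}
In this section we prove Theorem~\ref{t.perturb}(ii). We write $N=E^{cs}_f$. The letter $C$ denotes constants which do not depend on the parameters $\rho$, $\varepsilon$, $n$ introduced below.

\subsection{The perturbation}
Fix $z_0\neq p$ in the interior of $D$. This point is not periodic. Take a volume-preserving chart centered at $z_0$, with coordinates $(x^u,x^c,x^s)$ whose axes are tangent to $E^u$, $E^c$, $E^s$ at $z_0$. Inside the chart, we identify the tangent spaces by translation.

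Let $\phi(x^u,x^c)$ and $\chi(x^s)$ be smooth functions with small compact supports, such that $\chi=1$ near $0$ and $\overline\psi:=\partial_{x^c}\partial_{x^u_1}\phi$ is not identically zero. With $h=x^s_1\phi\chi$, we set
$$X_0=(\partial_{x^s_1}h)\,\partial_{x^u_1}-(\partial_{x^u_1}h)\,\partial_{x^s_1},\qquad\psi_0=\overline\psi\chi.$$
The field $X_0$ preserves the volume and equals $\phi\,\partial_{x^u_1}$ on $\{x^s=0\}$. Hence
\begin{equation}\label{e.model}
\int_{\{x^s=0\}}d\psi_0(\partial_{x^c}X_0)=-\int\overline\psi^{\,2}\neq0 .
\end{equation}

For $\rho>0$ small, let $B\subset B'$ be the balls of radii $\rho$ and $2\rho$ centered at $z_0$. We set $X=\rho X_0(\cdot/\rho)$ and $\psi=\rho\psi_0(\cdot/\rho)$, both supported in $B$. Let $(k_\sigma)$ be the flow of $X$. For $0<\varepsilon\leq\rho$, we consider
$$k=k_\varepsilon,\qquad g=f\circ k.$$
We have $|X|\leq C\rho$, $\|DX\|\leq C$, $|d\psi|\leq C$ and $\|d^2\psi\|\leq C/\rho$. The maps $k_\sigma$, $0\leq\sigma\leq\varepsilon$, are $C\varepsilon$-close to the identity in the $C^1$ topology and are bounded in the $C^2$ topology. So~\eqref{e.rates} and~\eqref{e.angles} hold for $g$ with uniform constants.

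Let $D_0=D\cap B'$. Its backward iterates have diameter $O(\rho)$ and converge to the orbit of $p$, so they avoid $B'$ when $\rho$ is small. Thus $D_0$ is also a piece of the unstable manifold of $p$ for $g$, with the same $t$, $m^+$ and $E^u$. Only the center field changes, from $V_f$ to $V_g$. Theorem~\ref{t.perturb}(ii) follows from the next statement, where $\psi$ is viewed as a function on $D_0$.

\begin{proposition}\label{p.response}
There is $c>0$ such that, for $\rho$ small and $0<\varepsilon\leq\rho$,
$$|\Theta_g(\psi)-\Theta_f(\psi)|\geq c\,\varepsilon\rho^{d+1}.$$
\end{proposition}

\subsection{Decomposition along the returns}
For $z\in D_0$ we write $z_n=g^n(z)$ and
$$\Lambda_n=\|Dg^n|_{E^c_g(z)}\|,\qquad\Pi_n=\nu(z_0')\cdots\nu(z_{n-1}'),\quad\text{where }z'_j=g^j(z).$$
In what follows $z_n$ always stands for $g^n(z)$; for $n=0$ we simply write $z$, so that $z_0$ remains the center of $B$. By~\eqref{e.rates},
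\begin{equation}\label{e.weights}
\Pi_n\Lambda_j\leq\theta^n\qquad\text{for all }0\leq j\leq n.
\end{equation}

Let $\xi_n(z)\in E^{cu}_g(z_n)$ be the vector orthogonal to $E^u_g(z_n)$ and equal to $Dg^nV_f(z)$ modulo $E^u_g(z_n)$. Its norm is comparable to $\Lambda_n$. For a subspace $E$ close to $N(z_n)$, let $\pi_E$ be the projection onto $E^u_g(z_n)$ along $E$. We define
$$\Phi_n(z,E)=d\psi_z\big(Dg^{-n}\,\pi_E\,\xi_n(z)\big).$$
We also denote by $k^*N$ the bundle $w\mapsto Dk^{-1}N(k(w))$.

\begin{lemma}\label{l.series}
We have $\Theta_g(\psi)-\Theta_f(\psi)=\sum_{n\geq0}T_n$, where
$$T_n=\int_{D_0}\big[\Phi_n(z,N(z_n))-\Phi_n(z,k^*N(z_n))\big]\,dm^+(z).$$
\end{lemma}

\begin{proof}
Let $V_n(z)$ be the vector equal to $V_f(z)$ modulo $E^u(z)$ whose image under $Dg^n$ belongs to $N(z_n)$. Then $V_0=V_f$ and
$$V_n=Dg^{-n}(\xi_n-\pi_N\xi_n).$$
Since $N$ is invariant under $f$, we have $Dg^{-1}N=k^*N$. Hence $V_{n+1}=Dg^{-n}(\xi_n-\pi_{k^*N}\xi_n)$, which gives $T_n=\int d\psi(V_{n+1}-V_n)\,dm^+$.

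The difference $V_n-V_g$ belongs to $E^u$, and its image under $Dg^n$ has norm at most $C\Lambda_n$. So $|V_n-V_g|\leq C\Pi_n\Lambda_n\leq C\theta^n$.
\end{proof}

The integrand of $T_n$ vanishes outside $D_n=\{z\in D_0:\ z_n\in B'\}$. On this set we use the chart to write $T_n=T_n'+T_n''$, where
\begin{align*}
T_n'&=\int_{D_n}\big[\Phi_n(z,N(z_n))-\Phi_n(z,N(k(z_n)))\big]\,dm^+,\\
T_n''&=\int_{D_n}\big[\Phi_n(z,N(k(z_n)))-\Phi_n(z,Dk^{-1}N(k(z_n)))\big]\,dm^+.
\end{align*}
The term $T'_n$ comes from the displacement of the point, and $T_n''$ from the derivative of $k$.

\subsection{Regularity along the iterates of $D_0$}
For $y\in T_zD$ we set $y_j=Dg^jy$ and $|y|_n=\sum_{j=0}^n|y_j|$. We denote by $\partial_y$ the derivative in the variable $z$ in the direction $y$, and by $\partial_E$ the derivative in the variable $E$.

\begin{lemma}\label{l.regular}
The subspace $E^{cu}_g(z_n)$ and the function $\log\Jac(g^n|_{D_0})$ are $C^1$ in $z$, and their derivatives along $y$ are bounded by $C|y|_n$. The function $\Phi_n$ is $C^1$, and for $z\in D_n$ and $|y_n|\leq\rho$,
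$$|\partial_y\Phi_n|+|\partial_E\Phi_n|+(1+|y|_n)\,|\Phi_n|\leq C(n+1)\theta^n.$$
\end{lemma}

\begin{proof}
Along $D_0$, the bundles $E^{cu}=TD$ and $E^u=\ker dt$ are $C^1$. So is the vector $\xi_0$, which is determined by $dt(\xi_0)=1$. Let $P_j(z)$ stand for $E^u_g(z_j)$ or $E^{cu}_g(z_j)$. By~\eqref{e.angles}, we have $|\partial_yP_{j+1}|\leq\theta|\partial_yP_j|+C|y_j|$. Therefore
$$\sum_{j=0}^n|\partial_yP_j|\leq C|y|_n.$$
This bounds by $C|y|_n$ the derivative of the logarithm of the Jacobian of $Dg^n$ on either bundle, which proves the first assertion.

The ratio of these two Jacobians is $|\xi_n|/|\xi_0|$. Hence $|\partial_y\xi_n|\leq C\Lambda_n|y|_n$. The map $Dg^{-n}\colon E^u_g(z_n)\to E^u(z)$ is a product of $n$ factors, whose norms $\nu(g^j(z))$ are bounded away from zero. Its norm is at most $\Pi_n$, and by the Leibniz rule its derivative along $y$ is at most $C\Pi_n|y|_n$. Using the bounds on $\psi$, we get
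$$|\Phi_n|+|\partial_E\Phi_n|\leq C\Pi_n\Lambda_n,\qquad|\partial_y\Phi_n|\leq C\rho^{-1}\Pi_n\Lambda_n|y|_n .$$

Now assume $|y_n|\leq\rho$ and decompose $y_n$ along $E^c_g\oplus E^u_g$. The unstable part is contracted in the past, so $|y_j|\leq C\rho(1+\Lambda_j/\Lambda_n)$. Here we use that $E^c$ is one-dimensional. With~\eqref{e.weights}, this gives $\Pi_n\Lambda_n|y|_n\leq C\rho(n+1)\theta^n$, and the lemma follows.
\end{proof}

\subsection{Effect of the displacement}
We first record two properties of the stable foliation of $f$.

\begin{lemma}\label{l.stable}
Let $w,w'$ be close points in a local stable leaf of $f$.
\begin{enumerate}[(i)]
\item $\angle(N(w),N(w'))\leq C\,d(w,w')$.
\item Let $\Sigma\ni w$ and $\Sigma'\ni w'$ be $C^2$ discs whose tangent spaces are close to $E^{cu}$. The stable holonomy from $\Sigma$ to $\Sigma'$ is absolutely continuous, and the logarithm of its Jacobian at $w$ is bounded in modulus by $C\big(d(w,w')+\angle(T_w\Sigma,T_{w'}\Sigma')\big)$.
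\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_j=d(f^j(w),f^j(w'))$, so that $d_j\leq C\theta^jd_0$. By~\eqref{e.angles} applied to $f^{-1}$, the angles $a_j$ between $N(f^j(w))$ and $N(f^j(w'))$ satisfy $a_j\leq\theta a_{j+1}+Cd_{j+1}$. They are bounded, so (i) follows.

The holonomy is absolutely continuous, with Jacobian
$$\prod_{j\geq0}\frac{\Jac(Df|Df^jT_w\Sigma)}{\Jac(Df|Df^jT_{w'}\Sigma')},$$
see~\cite[Chapter 7]{Pe}. The angles $b_j$ between $Df^jT_w\Sigma$ and $Df^jT_{w'}\Sigma'$ satisfy $b_{j+1}\leq\theta b_j+Cd_j$. The logarithm of the $j$-th factor is bounded by $C(b_j+d_j)$. Summing over $j$ gives (ii).
\end{proof}

The next lemma is the key estimate. Its bound is linear in $\varepsilon$, although $N$ is only H\"older continuous.

\begin{lemma}\label{l.displacement}
Let $\Phi(z,E)$ be a $C^1$ function, defined for $z\in D_n$ and $E$ close to $N(z_0)$, which vanishes when $z\notin\supp\psi$. Let
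$$K=\sup\big\{|\partial_y\Phi|+\rho|\partial_E\Phi|+(1+|y|_n)|\Phi|\big\},$$
where $z\in D_n$, $|y_n|\leq\rho$ and $E\in N(B')$. Then the integral
$$I(\sigma)=\int_{D_n}\Phi\big(z,N(k_\sigma(z_n))\big)\,dm^+(z)$$
satisfies $|I(\varepsilon)-I(0)|\leq CK\varepsilon\rho^{d+1}$.
\end{lemma}

\begin{proof}
Since $I$ is continuous, it is enough to prove that for each $\sigma\in[0,\varepsilon)$,
\begin{equation}\label{e.dini}
\limsup_{\delta\to0^+}\tfrac1\delta\,|I(\sigma+\delta)-I(\sigma)|\leq CK\rho^{d+1}.
\end{equation}
In this limit $n$, $\rho$, $\varepsilon$ and $\sigma$ are fixed.

The map $\iota_\sigma=k_\sigma\circ g^n$ is a $C^2$ embedding of $D_0$, with tangent spaces close to $E^{cu}$. For $\delta$ small and $z$ in a neighborhood of $\supp\psi$, the local stable leaf of $f$ through $\iota_{\sigma+\delta}(z)$ meets $\iota_\sigma(D_0)$ near $\iota_\sigma(z)$ at a unique point. We denote this point by $\iota_\sigma(\tau(z))$. The map $\tau$ is a homeomorphism onto its image and tends uniformly to the identity as $\delta\to0$. It fixes the points with $z_n\notin B$. In particular it preserves $D_n$, and its image contains $\supp\psi\cap D_0$.

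As $|X|\leq C\rho$, transversality gives
\begin{equation}\label{e.stable-distance}
d\big(\iota_{\sigma+\delta}(z),\iota_\sigma(\tau(z))\big)\leq C\delta\rho.
\end{equation}
It also shows that $z$ is joined to $\tau(z)$ by a segment in $D_0$, traveled in time $\delta$, whose velocity $y$ satisfies $|y_n|\leq C\rho$.

\begin{claim}
The Jacobian of $\tau$ for $m^+$ satisfies
$$|\log\Jac\tau(z)|\leq C\delta(1+|y|_n)+o(\delta),$$
uniformly in $z$.
\end{claim}
\begin{proof}
We have $\tau=\iota_\sigma^{-1}\circ\fh^s\circ k_\delta\circ\iota_\sigma$, where $\fh^s$ is the stable holonomy from $\iota_{\sigma+\delta}(D_0)$ to $\iota_\sigma(D_0)$. Since $\|DX\|\leq C$, the map $k_\delta$ changes volumes and tangent spaces by $O(\delta)$. We then apply Lemma~\ref{l.regular} and use that $k_\sigma$ is bounded in the $C^2$ topology. Between $z$ and $\tau(z)$, the logarithm of the density of $m^+$, the logarithm of the Jacobian of $\iota_\sigma$ and the tangent space of $\iota_\sigma(D_0)$ all vary by at most $C\delta|y|_n+o(\delta)$. By Lemma~\ref{l.stable}(ii) and~\eqref{e.stable-distance}, the logarithm of the Jacobian of $\fh^s$ obeys the announced bound too. Adding these contributions proves the claim.
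\end{proof}

Let $E=N(\iota_\sigma(\tau(z)))$ and $E'=N(\iota_{\sigma+\delta}(z))$. The change of variables $\tau$ in $I(\sigma)$ gives
$$I(\sigma+\delta)-I(\sigma)=\int_{D_n}\big[\Phi(z,E')-\Phi(\tau(z),E)\,\Jac\tau(z)\big]\,dm^+(z).$$
By Lemma~\ref{l.stable}(i) and~\eqref{e.stable-distance}, we have $\angle(E,E')\leq C\delta\rho$. Together with the claim, this bounds the integrand by
$$C\delta\big(\rho|\partial_E\Phi|+|\partial_y\Phi|+(1+|y|_n)|\Phi|\big)+o(\delta)\leq CK\delta+o(\delta).$$
Since $m^+(D_0)\leq C\rho^{d+1}$, we obtain~\eqref{e.dini}.
\end{proof}

\subsection{Proof of Proposition~\ref{p.response}}
We treat separately the returns and the first passage.
\medskip

\paragraph{\emph{The returns.}}
Let $n(\rho)$ be the smallest $n\geq1$ such that $f^n(B')$ meets $B'$. It goes to infinity as $\rho\to0$, because $z_0$ is not periodic. For $0<n<n(\rho)$ the set $D_n$ is empty and $T_n=0$.

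For any $n$, Lemmas~\ref{l.regular} and~\ref{l.displacement} give $|T_n'|\leq C(n+1)\theta^n\varepsilon\rho^{d+1}$. The same bound holds for $T''_n$, by Lemma~\ref{l.regular} and the inequality $\|Dk-\operatorname{Id}\|\leq C\varepsilon$. Therefore
$$\sum_{n\geq1}|T_n|\leq C\varepsilon\rho^{d+1}\sum_{n\geq n(\rho)}(n+1)\theta^n=o(\varepsilon\rho^{d+1}).$$
Here and below, $o(\cdot)$ refers to $\rho\to0$, uniformly in $\varepsilon\in(0,\rho]$.
\medskip

\paragraph{\emph{The term $T_0'$.}}
This term is unchanged if $\Phi_0$ is replaced by
$$\Phi(z,E)=\Phi_0(z,E)-\Phi_0(z,N(z_0))=d\psi_z\big((\pi_E-\pi_{N(z_0)})\xi_0\big).$$
Let $\omega$ be the oscillation of $N$ on $B'$, which goes to zero with $\rho$. For $E\in N(B')$ and $|y|\leq\rho$, we have $|\Phi|\leq C\omega$, $|\partial_y\Phi|\leq C(\omega+\rho)$ and $|\partial_E\Phi|\leq C$. Lemma~\ref{l.displacement} then gives $T_0'=o(\varepsilon\rho^{d+1})$.
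\medskip

\paragraph{\emph{The term $T_0''$.}}
Let $E=N(k(z))$ and $v=\xi_0-\pi_E\xi_0\in E$. The vector of $Dk^{-1}E$ which equals $v$ modulo $E^u$ is $v-\varepsilon\,\pi_E(DX\,v)+O(\varepsilon^2)$. Hence
$$T_0''=-\varepsilon\int_{D_0}d\psi\big(\pi_E(DX\,v)\big)\,dm^++O(\varepsilon^2\rho^{d+1}).$$
We rescale the chart by $1/\rho$ and let $\rho\to0$. The disc $D_0$ converges to a disc in $\{x^s=0\}$, and $\rho^{-(d+1)}m^+$ converges to a positive multiple of the Lebesgue measure. The projection $\pi_E$ converges to the projection on the coordinates $x^u$, and $v$ converges to a non-zero multiple of $\partial_{x^c}$. So $T_0''/(\varepsilon\rho^{d+1})$ converges to a non-zero multiple of the integral~\eqref{e.model}.
\medskip

With Lemma~\ref{l.series}, these three estimates prove the proposition. Since $\Theta_f(\psi)=0$ when $p$ is divergence free, Theorem~\ref{t.perturb}(ii) follows.
\qed

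\section{Generic failure of absolute continuity}\label{s.conclusion}
In this section we prove Theorems~\ref{t.generic} and~\ref{t.singular}. We use three known results, valid for $2\leq r\leq\infty$.
\begin{itemize}
\item[--] The ergodic diffeomorphisms contain an open and dense subset of $\PH^r_m(M)$ (Rodriguez Hertz, Rodriguez Hertz and Ures~\cite{HHU}).
\item[--] A $C^2$ diffeomorphism with an ergodic hyperbolic measure has a hyperbolic periodic point with the same number of positive exponents (Katok~\cite{Ka}).
\item[--] The diffeomorphisms having a periodic point are dense in $\PH^r_m(M)$ (the conservative $C^r$ closing lemma of Gan and Shi~\cite{GS}).
\end{itemize}

\subsection{Proof of Theorem~\ref{t.generic}}
Let us say that $f$ is \emph{obstructed} if it is ergodic, satisfies $\lambda^c(f)\geq0$, and has a center-expanding periodic point which is not divergence free. By Corollary~\ref{c.divergence}, such a diffeomorphism has no absolutely continuous center foliation. We define $\cU$ as the interior of the set of $f\in\PH^r_m(M)$ such that $f$ or $f^{-1}$ is obstructed. As $f$ and $f^{-1}$ have the same center foliations, it remains to prove that $\cU$ is dense.

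Let $\cV\subset\PH^r_m(M)$ be a non-empty open set. We can assume that all its elements are ergodic.

\begin{claim}
Up to reducing $\cV$ and passing to the inverses, $\lambda^c\geq0$ on $\cV$ and some $f\in\cV$ has a center-expanding periodic point.
\end{claim}
\begin{proof}
If $\lambda^c$ does not vanish identically on $\cV$, we can assume by continuity that it is positive on $\cV$. The volume is then a hyperbolic measure with $d+1$ positive exponents, and Katok's theorem gives the periodic point.

If $\lambda^c$ vanishes on $\cV$, the closing lemma gives $f\in\cV$ with a periodic point $p$. Suppose that its center eigenvalue has modulus one. We then compose $f$ with a volume-preserving diffeomorphism which is $C^\infty$ close to the identity, is supported near $p$, fixes $p$, and whose derivative at $p$ preserves the splitting, expands $E^c$ and contracts $E^s$. So in all cases we can assume that $p$ is center-expanding for $f$ or for $f^{-1}$. The inequality $\lambda^c\geq0$ holds on $\cV$ in both directions of time.
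\end{proof}

By Theorem~\ref{t.perturb}(ii), we can choose $f\in\cV$ so that this periodic point is not divergence free. By Theorem~\ref{t.perturb}(i), every diffeomorphism close to $f$ is obstructed. Hence $\cV$ meets $\cU$.
\qed

\subsection{Proof of Theorem~\ref{t.singular}}
Replacing $f$ by $f^{-1}$ if necessary, we can assume that $\lambda^c(f)>0$. The set of points $x$ at which $m^c_x$ has a finite positive derivative with respect to the arc length is invariant. It carries the absolutely continuous part of the center measures and is null for their singular part. By ergodicity, either almost every $m^c_x$ has a density, or almost every $m^c_x$ is singular. The first case is excluded by Proposition~\ref{p.positive} and Theorem~\ref{t.generic}.

We now cover $M$ by finitely many foliation boxes of $\cW^c$. In each box, we remove the points at which the conditional measure of the plaque is not defined or does not have an infinite derivative. What remains has full volume and meets each plaque in a set of zero length. Each leaf is a countable union of plaques, so the theorem follows.
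\qed

\end{document}
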